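\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lam}{{\rm lam}}
\newcommand{\hex}{{\rm hex}}

\begin{document}
\title{Lattice ground states of the Swift--Hohenberg\\ and Ohta--Kawasaki energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Swift--Hohenberg and Ohta--Kawasaki energies crystallize exactly near the order--disorder point. In the plane the ground state is striped, hexagonal or constant, in three parameter regions separated by two explicit thresholds. In three dimensions it is lamellar if the cubic term is small. The minimum is taken over all functions on all flat tori, and the minimizer is unique up to rigid motions.
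\end{abstract}

\section{Introduction}

Systems with a preferred wavelength and no preferred direction tend to form stripes or hexagonal arrays. Their standard Landau description is the energy per unit volume
\begin{equation}\label{E}
E(u)=\Big\langle \tfrac12\,u\,(\Delta+1)^2(-\Delta)^{-\sigma}u-\tfrac\epsilon2u^2-\tfrac g3u^3+\tfrac14u^4\Big\rangle,\qquad \sigma\in\{0,1\}.
\end{equation}
Here $u:\R^d\to\R$, $d=2,3$, is periodic with respect to an arbitrary lattice, and $\av{\cdot}$ is the average over a cell.
\begin{itemize}
\item For $\sigma=0$ this is the Swift--Hohenberg, or Landau--Brazovskii, energy \cite{SH,Br}.
\item For $\sigma=1$ we require $\av u=0$. The operator is then $-\Delta-2+(-\Delta)^{-1}$. After scaling and subtraction of the mean concentration, \eqref{E} is the Ohta--Kawasaki energy of a diblock copolymer melt \cite{OK} with the usual quartic double well. The coefficient $g$ measures the asymmetry of the blocks.
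\end{itemize}

Call $u$ a {\it ground state} if $E(u)\le E(v)$ for every periodic $v$, whatever its periods. Since the competing tori are arbitrarily large, it is not clear that a ground state exists. It has long been conjectured that in dimensions $d\ge2$ the least energy is attained by a crystal with a small cell; see \cite{Le,ACO,CPW,CMW}. We prove this near the point $\epsilon=g=0$, where $u=0$ loses stability. Put
\[
\epsilon=\delta^2a,\qquad g=\delta b,\qquad W(U)=-\tfrac a2U^2-\tfrac b3U^3+\tfrac14U^4,
\]
with $\delta>0$ small. Changing the sign of $u$, we may assume $b\ge0$.

The candidates bifurcate from two solutions of $(\Delta+1)\Phi=0$:
\begin{align*}
\Phi_\lam&=2\cos x_1, & A_\lam&=\sqrt{a/3},\\
\Phi_\hex&=2\textstyle\sum_{i=1}^3\cos (k_i\cdot x), & A_\hex&=\tfrac1{15}\big(b+\sqrt{b^2+15a}\big),
\end{align*}
where $k_1,k_2,k_3\in\R^2$ are unit vectors with sum zero. The amplitudes are critical points of $A\mapsto\av{W(A\Phi)}$, with critical values
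\[
e_\lam=-a^2/6,\qquad e_\hex=-aA_\hex^2-\tfrac{15}2A_\hex^4 .
\]
We write $(\Phi,A_0,e_0)$ for either triple, and $\Sigma$ for the group of rigid motions preserving $\Phi$. The first theorem is of a classical kind (cf.\ \cite{GSS}) and serves to name the candidates.

\begin{theorem}[Lattice solutions]\label{thm:exist}
Assume $a>0$ in the lamellar case, and $b>0$, $b^2+15a>0$ in the hexagonal case. For small $\delta$, the energy \eqref{E} has a critical point $u_\delta(x)=\delta U_\delta(k_\delta x)$ whose energy is also stationary under linear deformations of the cell. The function $U_\delta$ is $\Sigma$-invariant, and
\[
U_\delta=A_0\Phi+O(\delta^2),\qquad k_\delta=1+O(\delta^2),\qquad e_\delta:=\delta^{-4}E(u_\delta)=e_0+O(\delta^2).
\]
\end{theorem}

The next two theorems are the main results. Both hold for $\sigma=0$ and for $\sigma=1$.

\begin{theorem}[Planar ground states]\label{thm:2d}
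Let $d=2$ and $\kappa=(14+6\sqrt6)/15$. In each of the following cases there is $\delta_0=\delta_0(a,b)>0$ such that, for $\delta<\delta_0$, the ground states of \eqref{E} are exactly the rigid motions of
\begin{itemize}
\item[(a)] the lamellar solution $u_\delta$, if $a>\kappa b^2$;
\item[(b)] the hexagonal solution $u_\delta$, if $-\frac8{135}b^2<a<\kappa b^2$;
\item[(c)] the function $u=0$, if $a<-\frac8{135}b^2$.
\end{itemize}
\end{theorem}

\begin{theorem}[Lamellae in space]\label{thm:3d}
Let $d=3$. There is an absolute constant $\kappa_3>0$ such that, if $a>\kappa_3b^2$ and $\delta<\delta_0(a,b)$, the ground states of \eqref{E} are exactly the rigid motions of the lamellar solution $u_\delta$.
\end{theorem}

The scheme comes from the work of Rajaratnam and Sigal \cite{RS} on Chern--Simons vortex lattices. They bifurcate from the homogeneous state with the size of the cell as an unknown. They then write the energy, up to topological terms, as a square that vanishes on the kernel plus a quartic term that selects the lattice. In \cite{RS} this is used to compare the bifurcating lattices with one another. Here we write the nonlinear term too as a sum of squares, modulo divergences (Section \ref{sec:repr}). This representation is local, so it applies to every competitor, with constants independent of the torus.

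\paragraph{Related results.}
In one dimension, periodicity of minimizers was proved in \cite{LM,Mu}. For $d\ge2$, minimizers of the Ohta--Kawasaki energy and of its sharp interface version are known to distribute their energy uniformly \cite{ACO,Sp}. Lamellae minimize the sharp interface energy on small two-dimensional tori \cite{ST}. Sufficient conditions for the constant state to be minimal are given in \cite{SCN}. The thresholds in Theorem \ref{thm:2d} were obtained formally, from amplitude equations, in \cite{CMW}.

Exact stripes are known for certain Ising models \cite{GS} and for perimeter functionals with power-law kernels \cite{DR1,DR2}. Optimality of the hexagonal lattice is known for several systems of points \cite{BPT,OA,MS} and in the lowest Landau level \cite{Ab}. We know of no earlier result that identifies a non-constant ground state of \eqref{E} for $d\ge2$.

Bounding averages by adding derivatives and completing squares is the auxiliary function method, see \cite{CGHP}. The description of resonant quadruples on a circle, used in Lemma \ref{lem:symb}, is the observation behind \cite{Zy}.

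\paragraph{Remarks.}
1) The theorems say that $E\ge E(u_\delta)$ on every torus, and that $u_\delta$ is the only minimizer, up to rigid motions, on every torus on which it fits. In particular, $\delta_0$ does not depend on the torus.

2) The number $\delta_0$ is not computed, and the two threshold curves themselves are excluded. We prove nothing about the cylindrical and spherical phases in $d=3$, or about parameters far from onset.

\medskip
Section \ref{sec:exist} proves Theorem \ref{thm:exist}. Section \ref{sec:dist} gives a priori estimates and states the basic energy inequality, which is proved in Sections \ref{sec:repr} and \ref{sec:coex}. Theorems \ref{thm:2d} and \ref{thm:3d} are deduced in Section \ref{sec:min}. Two lemmas are proved in the appendices.

\section{Rescaling and existence result}\label{sec:exist}

For $u=\delta U$ and $V=(\Delta+1)U$ we have $E(u)=\delta^4\cE(U)$, where
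\[
\cE(U)=\frac1{2\delta^2}\av{V(-\Delta)^{-\sigma}V}+\av{W(U)} .
\]
Now dilate by a factor $k$, so that $\Delta$ becomes $k^2\Delta$. Put $K=(-k^2\Delta)^\sigma$ and
\[
\cK_\delta(U,\lambda)=W(U)+\lambda\,(k^2\Delta+1)U-\tfrac12\delta^2\lambda K\lambda .
\]
Completing the square gives, for every smooth $\lambda$ with the periods of $U$,
\begin{equation}\label{square}
\cE(U)=\av{\cK_\delta(U,\lambda)}+\frac1{2\delta^2}\av{PK^{-1}P},\qquad P=(k^2\Delta+1)U-\delta^2K\lambda .
\end{equation}
The function $U$ is a critical point of $\cE$ if and only if, for some $\lambda$,
\begin{equation}\label{EL}
(k^2\Delta+1)\lambda+W'(U)=0,\qquad (k^2\Delta+1)U=\delta^2K\lambda .
\end{equation}
For $\sigma=1$ the multiplier of the constraint $\av U=0$ is absorbed in $\lambda$.

We call a periodic solution of the Euler--Lagrange equations of a Lagrangian {\it stress free} if the average of the Lagrangian is stationary at $F=I$ when the solution is composed with a linear map $F$.

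\begin{proof}[Proof of Theorem \ref{thm:exist}]
Work in Sobolev spaces of $\Sigma$-invariant functions, where the kernel of $\Delta+1$ is spanned by $\Phi$. Put $U=A\Phi+\delta^2w$ with $w\perp\Phi$, and $k^2=1+\delta^2t$. We solve
\begin{gather*}
(k^2\Delta+1)\lambda+W'(U)=0,\qquad -tA\Phi+(k^2\Delta+1)w=K\lambda,\\
\av{\lambda\Delta U}+\tfrac12\sigma\delta^2\av{\lambda\Delta\lambda}=0
\end{gather*}
for $(A,\lambda,t,w)$. The first two equations are \eqref{EL}. The third says that $\av{\cK_\delta}$ is stationary under dilations.

At $\delta=0$ the system is triangular. The $\Phi$-component of the first equation says that $A$ is a critical point of $\av{W(A\Phi)}$, and $A_0$ is a nondegenerate one. With $U_0=A_0\Phi$, the first and third equations then determine $\lambda=\lambda_0$ by
\begin{equation}\label{lam0}
(\Delta+1)\lambda_0=-W'(U_0),\qquad \av{\lambda_0U_0}=0 .
\end{equation}
The second equation determines $t$ and $w$. The linearization is inverted in the same order. The implicit function theorem gives a solution $(U_\delta,\lambda_\delta,k_\delta)$ that is smooth in $\delta^2$.

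For hexagons, the derivative of $\av{\cK_\delta}$ in $F$ is a multiple of the trace, by symmetry. For lamellae, $\av{\cK_\delta}$ depends only on the wave number. So in both cases the third equation makes $(U_\delta,\lambda_\delta)$ stress free for $\cK_\delta$. Since $P=0$ at the solution, \eqref{square} gives the remaining claims.
\end{proof}

\section{Distance to the crystals}\label{sec:dist}

From now on constants do not depend on the torus or on small $\delta$, and $\|\cdot\|_p$ is the $L^p$ norm for the average $\av\cdot$. On each torus $\cE$ has a minimizer, and minimizers are smooth. The following lemma is proved in Appendix \ref{app:small}.

\begin{lemma}\label{lem:small}
For every $j$, minimizers satisfy $\|\delta U\|_{C^j}\to0$ as $\delta\to0$, uniformly in the torus.
\end{lemma}

A {\it $\delta$-crystal} is a rigid motion of $U_\delta$; we allow $\delta=0$. Let $J^jU=(U,\nabla U,\dots,\nabla^jU)$, and let $\cM^j_\delta$ be the compact set of $j$-jets of $\delta$-crystals. Put
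\[
D_j(x)=\operatorname{dist}(J^jU(x),\cM_\delta^j),\qquad \cD_j=D_j^2+D_j^4,\qquad \cV_j=\av{|J^jV|^2+|J^jV|^4}.
\]

Let $m=3$ for lamellae and $m=7$ for hexagons. A $0$-crystal is determined, smoothly, by its $(m-1)$-jet at one point. This is seen from \eqref{lamjet} and \eqref{hexjet} below. So for $j\ge m-1$ the $j$-jet embeds the compact manifold of rigid motions modulo $\Sigma$ onto $\cM_0^j$, and hence onto $\cM^j_\delta$ for small $\delta$.

A $\Sigma$-invariant function on $\R^d$ can therefore be regarded as a function on $\cM_\delta^m$. We extend it to all jets by nearest point projection and a cutoff. Applied to $\lambda_\delta$ and $U_0-U_\delta$, this gives $O(d)$-invariant functions $\Lambda_\delta,\Theta_\delta$, supported in a fixed compact set, with
\begin{equation}\label{ext}
\Lambda_\delta(J^mU_\delta)=\lambda_\delta,\qquad U_\delta+\Theta_\delta(J^mU_\delta)=U_0 .
\end{equation}
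Both $\Lambda_\delta-\Lambda_0$ and $\Theta_\delta$ are $O(\delta^2)$ with all derivatives.

Fix a large $C_0$ and put $\cD_*=\min(D_m,1)^2+(U^4-C_0)_+$, so that $\cD_*\le C\cD_m$.

\begin{lemma}\label{lem:local}
Let $j>m$.

(a) For $\delta=0$ and every smooth periodic $U$, we have $\av{\cD_j}\le C\av{\cD_*}+C\cV_j$.

(b) For small $\delta>0$ and every minimizer $U$, written in the coordinates dilated by $k_\delta$, we have $\av{\cD_j}\le C\av{\cD_*}$.
\end{lemma}

\begin{proof}
Let $I$ be the integral of $\cD_*$ over $B_1(x)$. In case (a), add to it the integral of $|J^jV|^2+|J^jV|^4$. It suffices to show $\cD_j(x)\le CI$.

Let $U_*$ be zero or a crystal. For balls $B'\Subset B''\subset B_1(x)$,
\begin{equation}\label{ell}
\|U-U_*\|_{C^j(B')}\le C\|U-U_*\|_{L^2(B'')}+C\min(I^{1/2},I^{1/4}).
\end{equation}
In case (a) this is the interior estimate for $\Delta+1$. In case (b) it holds without the last term. Indeed, $w=U-U_*$ solves $(k^2\Delta+1)^2w+K(cw)=0$, where $c$ is bounded with all derivatives by Lemma \ref{lem:small}.

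Taking $U_*=0$ gives $\|U\|_{C^j(B_{3/4}(x))}\le C(1+I^{1/4})$. This proves the claim unless $I$ is small. If $I$ is small, then $D_m$ is Lipschitz, and therefore uniformly small on $B=B_{1/2}(x)$.

For $y\in B$ let $U^y$ be the crystal whose $(m-1)$-jet at $y$ is nearest to that of $U$. The derivative of the map $y\mapsto U^y\in H^2(B)$ is a smooth function of $y$ and $J^mU(y)$. It vanishes when $J^mU(y)\in\cM_\delta^m$, because the map is constant when $U$ is a crystal. So it is $O(D_m(y))$. By the Poincar\'e inequality, some $y_0$ satisfies
\[
\int_B\|U^y-U^{y_0}\|^2_{H^2(B)}\,dy\le CI .
\]
Since $|U(y)-U^y(y)|\le D_m(y)$, we get $\|U-U^{y_0}\|^2_{L^2(B)}\le CI$. Now apply \eqref{ell} with $U_*=U^{y_0}$.
\end{proof}

The core of the paper is the following inequality, which does not involve $\delta$.

\begin{theorem}[Energy inequality]\label{thm:ineq}
Assume the hypotheses of Theorem \ref{thm:2d}(a), \ref{thm:2d}(b) or \ref{thm:3d}, and measure distances to the corresponding $0$-crystals. There are $j,c,C>0$ such that every smooth periodic $U$ satisfies
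\[
\av{W(U)+\Lambda_0(J^mU)V}\ge e_0+c\av{\cD_m}-C\cV_j .
\]
\end{theorem}

\section{Energy representation}\label{sec:repr}

In this section and the next, $\delta=0$ and $U$ is any smooth periodic function.

For polynomials $G,G'$ in the derivatives of $U$, write $G\cong G'$ if
\begin{equation}\label{cong}
G-G'=\divv X+\sum_\beta Y_\beta\,\partial^\beta V
\end{equation}
with polynomials $X,Y_\beta$. We may take $\deg X\le\deg(G-G')$ and $\deg Y_\beta<\deg(G-G')$. A homogeneous polynomial of degree $p$ has a symmetric Fourier symbol in $k_1,\dots,k_p$. It is $\cong0$ if this symbol lies in the ideal generated by the components of $\sum k_i$ and by the $|k_i|^2-1$.

A functional of $U$ is {\it negligible} if there is $j$ such that, for every $\eta>0$, it is bounded in modulus by $\eta\av{\cD_j}+C_\eta\cV_j$. We write $F\approx F'$ if $F-F'-\av{VY(J^mU)}$ is negligible for some smooth, compactly supported $Y$. We write $F\succeq F'$ if $F\ge F''\approx F'$ for some $F''$.

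\begin{lemma}\label{lem:calc}
(a) If $Y$ is a smooth function of a jet with at most cubic growth, then $\av{Y\partial^\beta V}\approx0$. In particular, $G\cong G'$ implies $\av G\approx\av{G'}$ in degrees at most four.

(b) If $R$ is a polynomial of degree at most two, then $\|J^iR\|_2^2\le C\|R\|_2^2$ up to a negligible term.
\end{lemma}

\begin{proof}
(a) If $Y$ vanishes on crystals, then $|Y|\le C(D_j+D_j^3)$, and the average is negligible by Young's inequality. So we may replace $Y$ by a compactly supported function of $J^mU$ that agrees with it on crystals. Integrate by parts once and repeat.

(b) Use a smooth Fourier cutoff, equal to one for $|\xi|\le2$, to write $U=U'+U''$. Here $U'$ has bounded spectrum, and $U''$ is the convolution of $V$ with an $L^1$ kernel. The inequality holds for $R(U')$ by Plancherel. The derivatives of $R(U)-R(U')$ are bounded by $C|J^jU''|(1+D_j+|J^jU''|)$, whose mean square is negligible.
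\end{proof}

\subsection{Lamellae}

\begin{proposition}\label{prop:lam}
Let $d=2$ or $3$. There is $\kappa_3>0$ such that $\av W-e_\lam\succeq c\av{\cD_*}$ for $a>\kappa_3b^2$.
\end{proposition}

\begin{proof}
The quantities
\[
\rho=U^2+|\nabla U|^2,\qquad M=\nabla U\otimes\nabla U-U\nabla^2U
\]
are constant on lamellae. We claim that
\begin{equation}\label{lamid}
U^4\cong\tfrac3{64}\big(8\rho^2+3|\nabla\rho|^2+|\nabla M|^2\big).
\end{equation}
Let $s,t,u$ denote $|k_1+k_2|^2$, $|k_1+k_3|^2$, $|k_1+k_4|^2$. Modulo the ideal, $s+t+u=4$ and $(k_1-k_2)\cdot(k_3-k_4)=t-u$. The symbols of $\rho$ and $M$ are $(4-s)/2$ and $(k_1-k_2)^{\otimes2}/2$. So, before symmetrization, the symbols of $\rho^2$, $|\nabla\rho|^2$, $|\nabla M|^2$ are
\[
(t+u)^2/4,\qquad s(t+u)^2/4,\qquad s(t-u)^2/4 .
\]
With $e=st+tu+us$, their cyclic sums are $8-e/2$, $\ e+\frac34stu$ and $e-\frac94stu$. The bracket in \eqref{lamid} therefore has cyclic sum $64$, while $U^4$ has cyclic sum $3$. This proves \eqref{lamid}.

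Since $\rho\cong2U^2$, we obtain for $b=0$
\begin{equation}\label{lamsos}
W-e_\lam\cong\tfrac3{32}\big(\rho-\tfrac43a\big)^2+\tfrac3{256}\big(3|\nabla\rho|^2+|\nabla M|^2\big).
\end{equation}
Put $S=(\rho-\frac43a)^2+|J^1\nabla M|^2+|J^1V|^2$. By Lemma \ref{lem:calc}, $\av W-e_\lam\succeq c\av S$. We show that $S\ge c\cD_*$.

Clearly $S\ge c(U^4-C_0)_+$. With subscripts on $U$ denoting derivatives, put
\[
\mu_{ijk}=U_iU_{jk}-U_kU_{ij}=\tfrac12(\partial_kM_{ij}-\partial_iM_{kj}).
\]
The parts of $\partial_l\mu_{ijk}$ that are antisymmetric and symmetric in $j,l$ are, respectively, $U_{il}U_{jk}-U_{kl}U_{ij}$ and $U_iU_{jkl}-U_kU_{ijl}$.

Suppose $S$ is small, and consider the matrix whose rows are $\nabla U$ and the $\nabla U_j$. All its $2\times2$ minors are $O(\sqrt S)$. Its norm is bounded above and below, because $\rho$ is close to $\frac43a$ and $\Delta U$ is close to $-U$. Hence $J^2U$ is within $O(\sqrt S)$ of a jet
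\begin{equation}\label{lamjet}
(p,\ qn,\ -p\,n\otimes n),\qquad |n|=1,\quad p^2+q^2=\tfrac43a .
\end{equation}
These are exactly the $2$-jets of lamellae. Let $T=\nabla^3U+qn^{\otimes3}$. The bounds on $\nabla M$, $\nabla\mu$ and $\nabla V$ show that $pT$, $\,q\,n\wedge T$ and the trace of $T$ are $O(\sqrt S)$. A symmetric tensor with $n\wedge T=0$ is a multiple of $n^{\otimes3}$, so $T=O(\sqrt S)$. Thus $D_3^2\le CS$, which settles $b=0$.

For $b\ne0$, let $G$ be the cubic with symbol $\prod_{i<j}\big(|k_i|^2|k_j|^2-(k_i\cdot k_j)^2\big)$. Modulo the ideal $k_i\cdot k_j=-\frac12$, so $G\cong\frac{27}{64}U^3$. The symbol vanishes when two of the $k_i$ are parallel. Hence $G$ and its differential vanish on lamellae, and $|G|\le C\cD_4$. By Lemma \ref{lem:local}(a), the cubic term of $W$ can be absorbed when $a=1$ and $b$ is small. Scaling $U$ by $\sqrt a$ gives the general case.
\end{proof}

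\subsection{Hexagons}

Let $d=2$ and $\partial_\pm=-i(\partial_1\pm i\partial_2)$. From here on $U_{\pm n}=\partial_\pm^nU$ for $n\ge1$. In the sequence $(U_n)$, the term with $n=0$ is $U$ itself. Note that $U_{-n}=(-1)^n\overline{U_n}$. The $U_n$ and the derivatives of $V$ are linear coordinates on jets. Modulo $V$, symbols are symmetric Laurent polynomials in variables $\zeta_i$ on the unit circle, and $U_n$ has symbol $\zeta^n$.

\begin{lemma}\label{lem:symb}
A homogeneous polynomial of degree $2$, $3$ or $4$ is $\cong0$ if its symbol vanishes, respectively, at all points
\[
(\zeta,-\zeta),\qquad(\zeta,e^{2\pi i/3}\zeta,e^{4\pi i/3}\zeta),\qquad(\zeta,-\zeta,\zeta',-\zeta').
\]
\end{lemma}

\begin{proof}
In degree $p$, the symbol is a polynomial in the elementary symmetric functions $\mathsf e_1,\dots,\mathsf e_p$ and in $\mathsf e_p^{-1}$. On the listed points $\mathsf e_1=\mathsf e_{p-1}=0$, and the remaining $\mathsf e_i$ are algebraically independent. So the symbol lies in the ideal generated by $\mathsf e_1=\sum\zeta_i$ and $\mathsf e_{p-1}/\mathsf e_p=\sum\zeta_i^{-1}$. Multiplication by these is the action of $\partial_+$ and $\partial_-$.
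\end{proof}

Define the {\it profile} $H(\theta)$ of a rotation invariant quartic as three times its symbol at $(1,-1,e^{i\theta},-e^{i\theta})$. It is a polynomial in $\cos^2\theta$. By the lemma, it determines the quartic up to $\cong$. With $s=2+2\cos\theta$, the profile of $U^2\,w(-\Delta)U^2$ is
\begin{equation}\label{prof}
w(0)+w(s)+w(4-s).
\end{equation}

\begin{lemma}\label{lem:pos}
If $H\ge0$ and $H(0)=0$, the quartic is $\cong$ to one whose average is always nonnegative.
\end{lemma}

\begin{proof}
Let $x=\cos^2\theta=(1-s/2)^2$. By the Markov--Luk\'acs theorem, a polynomial that is nonnegative on $[0,1]$ has the form $H=S_0+xS_1+(1-x)S_2$, where the $S_i$ are sums of squares of polynomials in $x$. Take
\[
w=\tfrac12(S_0+xS_1)+\tfrac1{16}s(4-s)^2S_2 .
\]
Then $w(0)=0$, $w\ge0$ on $[0,\infty)$, and \eqref{prof} equals $H$.
\end{proof}

We parametrize $(a,b)$ by $\alpha>0$ and $\tau\in[-\frac38,\frac3{16})$:
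\begin{equation}\label{par}
c_1=\tfrac38+\tau,\qquad c_2=\tfrac38-\tfrac32\tau,\qquad a=(\tfrac32+9\tau)\alpha^2,\qquad b=6c_2\alpha .
\end{equation}
Then $A_\hex=\alpha/2$, $\ e_\hex=-\frac94c_1\alpha^4$ and $\frac a2+c_2\alpha^2=3c_1\alpha^2$. The ratio $a/b^2$ increases with $\tau$. It equals $-\frac8{135}$ at $\tau=-\frac38$, where $e_\hex=0$. It equals $\kappa$ at $\tau_c=(\sqrt6-1)/12$, where $e_\hex=e_\lam$.

Let $q_0,q_1$ be real polynomials that take the values $(1,0,0,0)$ and $(0,1,0,0)$ at $s=0,1,3,4$. Put
\[
r_0=q_0(-\Delta)U^2,\quad r_2=-q_0(-\Delta)U_1^2,\quad Z=q_1(-\Delta)U^2,\quad R=Z-\alpha U .
\]

\begin{proposition}\label{prop:hexid}
One can choose $q_0,q_1$ so that
\begin{equation}\label{hexsos}
W-e_\hex\cong c_1\big(r_0-\tfrac32\alpha^2\big)^2-\tau|r_2|^2+c_2R^2+h,
\end{equation}
where $h$ is a quartic whose profile satisfies $H(0)=0$ and $H\ge c\sin^23\theta$.
\end{proposition}

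\begin{proof}
Lemma \ref{lem:symb} gives $r_0\cong U^2$ and $ZU\cong U^3$. So the terms of degree at most three in \eqref{hexsos} agree, and we set $h=\frac14U^4-c_1r_0^2+\tau|r_2|^2-c_2Z^2$.

Write $[q]=q(s)^2+q(4-s)^2$. The profiles of $U^4$, $r_0^2$, $|r_2|^2$, $Z^2$ are $3$, $\,1+[q_0]$, $\,\cos2\theta+[q_0]$, $\,[q_1]$. Hence
\[
H=\beta(s)-\tfrac38[q_0]-c_2[q_1],\qquad\beta(s)=\tfrac38-\tfrac12\tau s(4-s).
\]
Here $\beta>0$ on $[0,4]$, $\beta(0)=\frac38$ and $\beta(1)=c_2$. Also $4\sin^23\theta=s(4-s)(s-1)^2(s-3)^2$. Take
\[
q_0=(1-s)\big(1-\tfrac s3\big)\big(1-\tfrac s4\big)^n,\qquad q_1=p(s)\big(1-\tfrac19(s-1)^2\big)^n,
\]
where $p$ is a fixed polynomial with $p(0)=p(3)=0$, $p(1)=1$ and $2c_2p'(1)=\beta'(1)$.

By symmetry it suffices to consider $s\in[0,2]$. On small neighbourhoods of $0$ and $1$ we have, respectively,
\[
H\ge c\min(ns,1)-Cs,\qquad H\ge c\min\big(n(s-1)^2,1\big)-C(s-1)^2 .
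\]
The neighbourhoods and the constants do not depend on $n$. Outside any fixed such neighbourhoods, $H\to\beta$ uniformly as $n\to\infty$. So a large $n$ gives the claim.
\end{proof}

\begin{proposition}\label{prop:hex}
For $-\frac38<\tau<0$ we have $\av W-e_\hex\succeq c\av{\cD_*}$.
\end{proposition}

\begin{proof}
Choose $j\ge7$ larger than the orders of $r_0$, $r_2$ and $J^3R$. Consider the vectors $X=(U_{n+3})$ and $X'=(U_{n-3})$, $|n|\le j-3$, which have the same length. Put
\begin{equation}\label{minors}
\Omega=\sum_{n,n'}|X_nX'_{n'}-X'_nX_{n'}|^2\ \ge\ |X|^2\min_{|\omega|=1}|X-\omega X'|^2 .
\end{equation}
The symbol of each minor is $\frac12(\zeta^3\zeta'^{-3}-\zeta^{-3}\zeta'^3)(\zeta^n\zeta'^{n'}-\zeta^{n'}\zeta'^n)$. So the profile of $\Omega$ lies between $0$ and $C\sin^23\theta$, and Lemma \ref{lem:pos} applies to $h-c\Omega$ for small $c$. By \eqref{hexsos} and Lemma \ref{lem:calc}, $\av W-e_\hex\succeq c\av S$, where
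\[
S=\Omega+(r_0-\tfrac32\alpha^2)^2+|r_2|^2+|J^3R|^2+|J^{j-2}V|^2+|J^{j-2}V|^4 .
\]
It remains to show that $S\ge c\cD_j$.

The jets with $J^{j-2}V=0$ and $X=\omega X'$ are those of the functions
\begin{equation}\label{hexjet}
2\re\sum_{l=1}^3A_le^{ik_l\cdot x},\qquad k_l=e^{2\pi il/3}\zeta\in\mathbb C=\R^2,\quad \zeta^6=\omega .
\end{equation}
On such a function,
\begin{gather*}
r_0=2\sum|A_l|^2,\qquad r_2=2\sum|A_l|^2k_l^2,\\
R=2\re\sum\big(2\bar A_{l+1}\bar A_{l+2}-\alpha A_l\big)e^{ik_l\cdot x}.
\end{gather*}
The pair $(r_0,r_2)$ is an invertible linear function of the three numbers $|A_l|^2$. The jet $J^3R$ determines the three coefficients of $R$ linearly. So $S$ vanishes exactly when $|A_l|=\alpha/2$ and $A_1A_2A_3>0$, that is, on $\cM_0^j$.

Near $\cM^j_0$, \eqref{minors} puts the jet within $O(\sqrt S)$ of the jet of a function \eqref{hexjet}. For this function, the numbers $|A_l|-\alpha/2$ and $\arg(A_1A_2A_3)$ are $O(\sqrt S)$. Hence $D_j^2\le CS$ there. Finally, the quartic part of $S$ vanishes only at the zero jet, so $S\ge c|J^jU|^4$ for large jets. Compactness covers the remaining jets.
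\end{proof}

\section{The coexistence point. Proof of Theorem \ref{thm:ineq}}\label{sec:coex}

For $\tau>0$ one of the squares in \eqref{hexsos} has the wrong sign. We control it by averaging on a large scale.

\begin{proposition}\label{prop:coex}
Let $d=2$ and $\tau=\tau_c$, so that $e_\lam=e_\hex=e_0$. Then $\av W\succeq e_0$, whether distances are measured to the lamellar or to the hexagonal crystals.
\end{proposition}

\begin{proof}
Let $\chi$ be the convolution of $(1+|x|^2)^{-3}$ with a nonnegative radial Schwartz function of compact spectrum, normalized to have integral one. Then $\chi>0$ and $|\nabla\chi|\le C\chi$. Let $\bA$ be convolution with $L^{-2}\chi(\cdot/L)$, where $L$ is large.

The letter $\cR$ stands for any bound $C\av{\cD_j}+C_L\cV_j$ with $C$ and $j$ independent of $L$. It suffices to prove
\[
\av W\ge e_0+\av{VY}-\cR/L
\]
with $Y$ independent of $L$. Call a function $f$ {\it slow} if
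\[
\|f-f_0\|_2^2+L^2\|\nabla f\|_2^2\le\cR
\]
for a smooth function $f_0$ of a jet of $U$, independent of $L$ and of at most quadratic growth. On either kind of crystal, $r_0$ equals the constant $N_0=A_0^2\av{\Phi^2}$. Hence $\|r_0-N_0\|_2^2\le\cR$.

{\it Step 1.} Since $\partial_-(U_1^2)=\partial_+(U^2)-2U_1V$, we have
\[
\partial_-r_2+\partial_+r_0=v:=2q_0(-\Delta)(U_1V),
\]
and $\|v\|_2^2$ is negligible. So the Fourier coefficients satisfy $\big||\hat r_2|-|\hat r_0|\big|\le|\hat v|/|\xi|$ for $\xi\ne0$. Also $|1-\hat\chi(L\xi)|\le C\min(1,L^2|\xi|^2)$. By Plancherel, $\bA r_0$ and $\bA r_2$ are slow, with $f_0=N_0$ and $f_0=r_2$, and
\begin{equation}\label{filter}
\av{r_0^2-|r_2|^2}=\av{(\bA r_0)^2-|\bA r_2|^2}+O(\cR/L).
\end{equation}

{\it Step 2.} By Lemma \ref{lem:symb}, each of
\[
G_1=r_0-\tfrac12(U^2+|U_2|^2),\quad G_2=r_2-UU_2,\quad G_3=|U_2|^2-U^2,\quad G_4=U_2Z
\]
has the form $G=\divv X+G'$, where $G'=\sum Y_\beta\partial^\beta V$. Every term of $G$ has an even number of derivatives, so we may take every term of $X$ to have an odd number.

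Crystals have a centre of symmetry. So on a crystal $X$ is a trigonometric polynomial of mean zero, whose frequencies have lengths in a fixed finite set. Choose a polynomial $p$ with $p(0)=1$ such that $X'=p(-\Delta)X$ vanishes on crystals. Then $|X'|\le C(D_j+D_j^{\deg G})$ and
\begin{equation}\label{AG}
\bA G=\bA'\divv X'+\bA G',\qquad \bA'=\bA\,p(-\Delta)^{-1}.
\end{equation}
The operator $\bA'$ is bounded on $L^2$ and $L^4$, uniformly for large $L$. In particular $\bA G_1$ and $\bA G_2$ are slow, with $f_0=0$. So the functions
\[
N=\tfrac12\bA(U^2+|U_2|^2),\qquad Q=\bA(UU_2)
\]
are slow. They satisfy $|Q|\le N$ and $|\nabla N|+|\nabla Q|\le CN/L$.

Fix a small $n_0\in(0,N_0)$ and put $\mu=\bar Q/\max(N,n_0)$. Then $|\mu|\le1$ and $|\nabla\mu|\le C/L$. Both $\mu$ and $|\mu|^2$ are slow with bounded $f_0$; for $\mu$, take a cutoff of $\bar r_2/N_0$.

Suppose that either $f$ is slow and $G\in\{G_1,G_2,G_3\}$, or $f=\mu$ and $G=G_4$. Then
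\begin{equation}\label{slow}
\av{f\,\bA G}=\av{f_0G'}+O(\cR/L).
\end{equation}
Indeed, by \eqref{AG} the difference equals $-\av{\bA'\nabla f\cdot X'}+\av{(\bA f-f_0)G'}$. The first term is $O(\cR/L)$ by H\"older's inequality; for $G_4$ we also use $\|\nabla\mu\|_4^4\le\cR/L^4$. The second term is $O(\cR/L)$ by Young's inequality. Here we use $\|\bA f-f_0\|_2^2\le\cR$, the bound $|G'|\le C|J^jV|(1+D_j)^{\deg G-1}$, and, for $G_4$, the boundedness of $\bA f-f_0$. By Lemma \ref{lem:calc}(a), $\av{f_0G'}\approx0$, and this term does not depend on $L$.

{\it Step 3.} At each point $x$, expand the inequality $\bA|R+\alpha\mu(x)U_2|^2\ge0$ with $\mu(x)$ frozen. Since $2\re(\mu Q)-|\mu|^2N\ge|Q|^2/\max(N,n_0)$, this gives
\begin{equation}\label{CS}
\bA R^2\ge\frac{\alpha^2|Q|^2}{\max(N,n_0)}-2\alpha\re(\mu\,\bA G_4)-\tfrac12\alpha^2|\mu|^2\bA G_3 .
\end{equation}
In \eqref{hexsos}, write $c_1r_0^2-\tau|r_2|^2=\frac38r_0^2+\tau(r_0^2-|r_2|^2)$. Use $\av{r_0^2}\ge\av{(\bA r_0)^2}$, \eqref{filter} and \eqref{CS}. By \eqref{slow} we may drop the last two terms of \eqref{CS}, and replace $\bA r_0=N+\bA G_1$ by $N$ and $\bA r_2=Q+\bA G_2$ by $Q$. We obtain $\av W\ge\av F+\av{VY}-\cR/L$, where
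\[
F=c_1N^2-3c_1\alpha^2N+\Big(\frac{c_2\alpha^2}{\max(N,n_0)}-\tau\Big)|Q|^2 .
\]
If $N\ge n_0$, then $F$ is affine in $|Q|^2\in[0,N^2]$. Its values at the two endpoints are
\[
c_1\big(N-\tfrac32\alpha^2\big)^2+e_\hex\qquad\text{and}\qquad\tfrac38\big(N-\tfrac23a\big)^2+e_\lam .
\]
If $N<n_0$, then $F\ge-Cn_0>e_0$, provided $n_0$ is small. So $F\ge e_0$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
We first show that $\av W-e_0\succeq c\av{\cD_*}$. For $d=3$ this is Proposition \ref{prop:lam}.

For planar lamellae, fix $a$. Then $W$ is affine in $b$, while $e_0$ and the crystals do not depend on $b$. Take a convex combination of Proposition \ref{prop:lam} at $b=0$ and Proposition \ref{prop:coex}.

For hexagons, fix $\alpha$. By \eqref{par}, $W-e_0$ is affine in $\tau$, and the crystals do not depend on $\tau$. Take a convex combination of Propositions \ref{prop:hex} and \ref{prop:coex}.

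By Lemma \ref{lem:local}(a), negligible terms can now be absorbed, and we get
\[
\av{W-VY(J^mU)}\ge e_0+c\av{\cD_m}-C\cV_j .
\]
Averaging over $O(d)$, we may take $Y$ invariant. The inequality is an equality at $U=A_0\Phi$. Along any variation of this function, its last two terms are of second order.

Put $y=Y(J^m(A_0\Phi))$, which is $\Sigma$-invariant. Periodic variations give $(\Delta+1)y=W'(A_0\Phi)$, and dilations give $\av{y\Phi}=0$. By \eqref{lam0}, $y=-\lambda_0$. So $Y+\Lambda_0$ vanishes on crystals, and replacing $Y$ by $-\Lambda_0$ costs only a negligible term.
\end{proof}

\section{Energy minimizers. Proof of Theorems \ref{thm:2d} and \ref{thm:3d}}\label{sec:min}

Passing from $\delta=0$ to $\delta>0$ produces errors of size $\delta^2$. For an exact result they must be bounded by $C\delta^2\av{\cD_j}$. The next lemma, proved in Appendix \ref{app:null}, achieves this.

\begin{lemma}\label{lem:null}
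Let $G$ be a smooth $O(d)$-invariant function of a jet. Suppose that $U_\delta$ is a stress free solution of the Euler--Lagrange equation of $G$, and let $\bar G$ be the average of $G$ on $U_\delta$. Then there are an integer $j$ and a smooth vector function $X$ of a jet such that
\[
G=\bar G+\divv X+O(D_j^2)
\]
on bounded sets of jets. On such sets, $X$, its derivatives and the implied constant are bounded linearly in terms of finitely many derivatives of $G$, uniformly in small $\delta$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:2d}(a,b) and \ref{thm:3d}]
It suffices to show that a minimizer $U$ on any torus with $\cE(U)\le e_\delta$ is a $\delta$-crystal. We use the coordinates dilated by $k=k_\delta$. Let $D_j$ be the distance of $J^jU$ to the $\delta$-crystals, and put $\mathfrak D=\av{\cD_m}$. By Lemma \ref{lem:local}(b), $\av{\cD_j}\le C_j\mathfrak D$ for all $j$. Below, $j'$ is a sufficiently large fixed integer.

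{\it Step 1: a cutoff.} Let $\psi=e^{-\sqrt{1+|x|^2}}*U^2$ and $\mathcal B=\{\psi\ge C_1\}$. Since $U^2\le C+2D_m^2$, Chebyshev's inequality gives $\av{1_{\mathcal B}}\le C\mathfrak D$ for large $C_1$. Let $\vartheta$ be a smooth function of $\psi$, equal to $1$ for $\psi\le C_1$ and to $0$ for $\psi\ge2C_1$. All derivatives of $\vartheta$ are bounded. By \eqref{ell}, all derivatives of $U$ are bounded on the support of $\vartheta$.

Define
\[
\lambda=\vartheta\Lambda_\delta(J^mU),\qquad\tilde U=U+\vartheta\Theta_\delta(J^mU),\qquad\tilde V=(\Delta+1)\tilde U .
\]
With this $\lambda$, let $P$ be as in \eqref{square}, and put $\Pi=\delta^{-2}\av{PK^{-1}P}$. Then
\begin{equation}\label{split}
\cE(U)=\tfrac12\Pi+\av G+\av{W(\tilde U)+\vartheta\Lambda_0(J^m\tilde U)\tilde V},
\end{equation}
where $G=\cK_\delta(U,\lambda)-W(\tilde U)-\vartheta\Lambda_0(J^m\tilde U)\tilde V$.

{\it Step 2: the term $G$.} It vanishes outside the support of $\vartheta$ and is $O(\delta^2)$ everywhere. Off $\mathcal B$ it is the local Lagrangian
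\[
\cK_\delta\big(U,\Lambda_\delta(J^mU)\big)-\cK_0\big(\tilde U,\Lambda_0(J^m\tilde U)\big),\qquad\tilde U=U+\Theta_\delta(J^mU).
\]
This is $O(\delta^2)$ with all derivatives on bounded sets of jets.

By \eqref{ext}, at $U=U_\delta$ the arguments of $\cK_\delta$ and $\cK_0$ are the stress free solutions of Section \ref{sec:exist}. A variation or a linear deformation of $U_\delta$ changes these arguments by a variation and a linear deformation. By the chain rule, $U_\delta$ is a stress free solution for this Lagrangian, and its average there is $e_\delta-e_0$.

Apply Lemma \ref{lem:null}. We have $\av{\divv(\vartheta X)}=0$, and all terms are $O(\delta^2)$ on $\mathcal B$. Hence
\begin{equation}\label{G}
\av G=e_\delta-e_0+O(\delta^2\mathfrak D).
\end{equation}

{\it Step 3: distances.} Let $\tilde D_m$ be the distance of $J^m\tilde U$ to $\cM^m_0$. Extend the function $J^m(A_0\Phi-U_\delta)$ from $\cM^m_\delta$ to a map $\Psi$ on $m$-jets that is $O(\delta^2)$ in $C^1$. Then ${\rm id}+\Psi$ is bi-Lipschitz and maps $\cM_\delta^m$ onto $\cM_0^m$. Moreover,
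\[
J^m\tilde U=({\rm id}+\Psi)(J^mU)+O\big(\delta^2(D_{j'}+1_{\mathcal B})\big).
\]
Therefore $\av{\tilde D_m^2+\tilde D_m^4}\ge c\mathfrak D$ for small $\delta$.

{\it Step 4: the term $\tilde V$.} Let $j$ be as in Theorem \ref{thm:ineq}, and put $\tilde\cV=\av{|J^j\tilde V|^2+|J^j\tilde V|^4}$. Off $\mathcal B$, both $\tilde V$ and $P$ are local functions that vanish on $\delta$-crystals. Hence
\[
|\tilde V-P|\le C\delta^2(D_{j'}+1_{\mathcal B}),\qquad|J^{j+1}\tilde V|\le C(D_{j'}+1_{\mathcal B}).
\]
Let $\varphi$ be a mollifier at scale $\eta<1$. For $p=2,4$,
\[
\|J^j\tilde V\|_p\le C\eta\|J^{j+1}\tilde V\|_p+C_\eta\|\tilde V-P\|_p+\|J^j\varphi*P\|_p .
\]
By Plancherel, $\|J^j\varphi*P\|_2^2\le C_\eta\delta^2\Pi$. Lemma \ref{lem:small} gives $\delta\|P\|_\infty=o(1)$, so also $\|J^j\varphi*P\|_4^4=o(1)\Pi$. For fixed $\eta$ and $\delta\to0$ we conclude that
\begin{equation}\label{Vt}
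\tilde\cV\le\big(C\eta^2+o(1)\big)\mathfrak D+o(1)\Pi .
\end{equation}

{\it Step 5: conclusion.} Removing $\vartheta$ from the last term of \eqref{split} costs at most $C(\mathfrak D\tilde\cV)^{1/2}$. Apply Theorem \ref{thm:ineq} to $\tilde U$, and use \eqref{G} and Step 3. We find
\[
0\ge\cE(U)-e_\delta\ge\tfrac12\Pi+(c-C\delta^2)\mathfrak D-C\tilde\cV .
\]
Choose first $\eta$ and then $\delta$ small. By \eqref{Vt}, $\mathfrak D=0$. The proof of Lemma \ref{lem:local} then shows that $U$ coincides with a crystal near every point. By connectedness, $U$ is a crystal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}(c)]
The case $b=0$ is trivial. If $b>0$ and $\eta>0$ is small, then $W-\eta(U^2+U^4)$ is at least $1-4\eta$ times a potential of the same form with $\tau=-\frac38$. By \eqref{hexsos}, Lemma \ref{lem:pos} and integration by parts,
\[
\av W\ge\eta\av{U^2+U^4}+\av{VY},
\]
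where $Y$ is a polynomial with terms of degrees one to three. Completing the square gives
\[
\cE(U)\ge\eta\av{U^2+U^4}-\tfrac12\delta^2\av{|\nabla^\sigma Y|^2}.
\]
For a minimizer, Lemma \ref{lem:small} bounds the last term by $o(1)\av{|J^jU|^2+|J^jU|^4}$. By the interior estimate \eqref{ell} with $U_*=0$, this is $o(1)\av{U^2+U^4}$. Since $\cE(U)\le0$, we get $U=0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:small}}\label{app:small}

Put $u=\delta U$ and $f=u^3-\delta bu^2-\delta^2au$. By \eqref{EL} with $k=1$, there is a periodic $\mu$ with
\[
(\Delta+1)u=(-\Delta)^\sigma\mu,\qquad(\Delta+1)\mu=-f .
\]
Let $|u|$ attain its maximum $M$ at $x_0$, and put $\nu=\|u\|_{L^4(B_1(x_0))}$. For small $\gamma$ let $\chi=\exp(-\sqrt{1+\gamma^2|x-x_0|^2})$, and let $\|\cdot\|$ be the norm of $L^2(\R^d,\chi\,dx)$. Testing the second equation with $\chi u$ gives
\begin{equation}\label{weighted}
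\int\chi uf+\int\chi\mu(-\Delta)^\sigma\mu=-\int\mu(2\nabla\chi\cdot\nabla u+u\Delta\chi)=\int u(2\nabla\chi\cdot\nabla\mu+\mu\Delta\chi).
\end{equation}

{\it The case $\sigma=0$.} Take $\gamma=\delta$. The first equation gives $\|\nabla u\|\le C(\|u\|+\|\mu\|)$. So \eqref{weighted} implies $\|u^2\|^2\le C\delta^2\|u\|^2$, and by the Cauchy--Schwarz inequality $\nu^4\le C\delta^{4-d}$. Now use the interior estimate for $(\Delta+1)^2u=-f$ and the embedding $W^{4,4/3}\subset L^\infty$. They give $M\le C(\nu+\nu^3)$.

{\it The case $\sigma=1$.} Take $\gamma=\delta/(1+M)$. The second equation gives $\|\mu\|\le C(\|\nabla\mu\|+\|f\|)$. So \eqref{weighted} implies
\[
\int\chi uf\le C\big(\gamma^2\|u\|^2+\gamma\|u\|\|f\|+\gamma^2\|f\|^2\big).
\]
Since $\|f\|\le C(1+M)\|u^2\|+C\delta^2\|u\|$, we again have $\|u^2\|^2\le C\delta^2\|u\|^2$. Hence $\nu^4\le C\delta^{4-d}(1+M)^d$.

The function $\phi=u+\mu$ satisfies $-\Delta\phi=u$ and $\phi=\Delta u+2u-f$. By the first relation, $\phi(x_0)$ differs by $O(M)$ from a smooth radial average of $\phi$ over $B_1(x_0)$. By the second, that average is $O(1+M+\nu^3)$. Evaluating the second relation at $x_0$ gives $M^3\le C(1+M^2+\nu^3)$. Thus $M\le C(1+M)^{d/4}$, so $M$ is bounded.

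In both cases $M\le C$ and $\nu\to0$. Interior estimates for $(\Delta+1)^2u+(-\Delta)^\sigma f=0$ now bound all derivatives of $u$. Therefore $M\to0$, and by interpolation all derivatives of $u$ tend to zero. \qed

\section{Proof of Lemma \ref{lem:null}}\label{app:null}

Here ``periodic'' means invariant under the translations in $\Sigma$. As in \eqref{ext}, a $\Sigma$-equivariant field along $U_\delta$ is an $O(d)$-equivariant function on the manifold of jets of crystals, and we extend it to all jets.

Apply this to the vector field $\nabla\Delta^{-1}(G(U_\delta)-\bar G)$. Subtracting $\bar G$ and the divergence of the extension preserves the hypotheses. So we may assume that $G$ vanishes on crystals.

Let $\ell$ be the linearization of $G$ at $U_\delta$, a linear differential operator. The Euler--Lagrange equation says that $\ell^*1=0$. Hence $\ell\varphi=\divv p\varphi$ for a vector valued differential operator $p$ with periodic coefficients. Averaging over the point group, we make $p$ equivariant under $\Sigma$.

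For a Killing field $\xi$, put $\varphi_\xi=\xi\cdot\nabla U_\delta$. These functions form the tangent space to the family of crystals. Therefore $\divv p\varphi_\xi=\ell\varphi_\xi=0$. We claim that the spectrum of $p\varphi_\xi$ avoids the origin. We have
\[
p(x_k\partial_iU_\delta)=x_k\,p(\partial_iU_\delta)+z_{ik},\qquad\ell(x_k\partial_iU_\delta)=(p\,\partial_iU_\delta)_k+\divv z_{ik},
\]
with $z_{ik}$ periodic. The stress free condition says that the second expression has mean zero. So $p(\partial_iU_\delta)$ has mean zero. Since $x\mapsto-x$ belongs to $\Sigma$, the field $z_{ik}$ is odd and also has mean zero. This proves the claim.

We can therefore define the antisymmetric tensor
\[
(\omega_\xi)_{ik}=\Delta^{-1}\big(\partial_k(p\varphi_\xi)_i-\partial_i(p\varphi_\xi)_k\big),\qquad\text{for which }\ \divv\omega_\xi=p\varphi_\xi .
\]
It depends linearly and equivariantly on $\varphi_\xi$. The function $\varphi_\xi$ is determined by its $m$-jet at any point. Using the orthogonal projection of $m$-jets onto the tangent space of $\cM^m_\delta$, we can thus write $\omega_\xi=q\varphi_\xi$. Here $q$ is an equivariant differential operator with values in antisymmetric tensors. Put $\tilde p=p-\divv q$. Then $\divv\tilde p=\ell$, and $\tilde p$ annihilates every $\varphi_\xi$.

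Take $j>m+1$ larger than the order of $G$, and regard $\tilde p$ as a field of linear forms on $(j-1)$-jets along $\cM_\delta^{j-1}$. Let $\pi$ be the nearest point projection onto this manifold. Near the manifold put
\[
X(J)=\tilde p_{\pi(J)}\big(J-\pi(J)\big),
\]
and cut this off further away. Then $X$ vanishes on the manifold. Its differential there is $\tilde p$, because $\tilde p$ annihilates tangent vectors. So $G-\divv X$ vanishes on $\cM^j_\delta$ together with its differential, and Taylor's formula gives the result. Every step is linear in $G$ and uniform in small $\delta$. \qed

\end{document}
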